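\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{terminology}[theorem]{Terminology}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\RMod}{\mathsf{RMod}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Spaces}{\mathsf{Spaces}}
\newcommand{\PShv}{\mathsf{PShv}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Obj}{\mathsf{Obj}}
\newcommand{\Pair}{\mathsf{Pair}}
\newcommand{\Aff}{\mathsf{Aff}}
\newcommand{\Free}{\mathsf{Free}}
\newcommand{\Sym}{\mathsf{Sym}}
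\newcommand{\Seg}{\mathsf{Seg}}
\newcommand{\Nec}{\mathsf{Nec}}
\newcommand{\Pic}{\mathsf{Pic}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\rigid}{\mathsf{rigid}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\supp}{\mathsf{supp}}
\DeclareMathOperator*{\colim}{\mathsf{colim}}
\DeclareMathOperator*{\limit}{\mathsf{lim}}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\bit}[1]{\textbf{\textit{#1}}}

\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cV{\mathcal V}
\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\CC{\mathbb C}\def\FF{\mathbb F}\def\NN{\mathbb N}\def\PP{\mathbb P}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\sB{\mathsf B}\def\sC{\mathsf C}\def\sH{\mathsf H}\def\sO{\mathsf O}
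\def\bDelta{\mathbf\Delta}

\begin{document}

\title{Tannaka duality for rigid higher braided categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reconstruct rigid higher braided categories from algebras over a little disks operad.
For $n\geq 5$, we prove that each $\cE_{n-1}$-monoidal $(\infty,1)$-category with duals is the limit of its representations by free modules over $\cE_n$-algebras.
In particular, it is a full monoidal subcategory of the modules over a single $\cE_n$-algebra in a symmetric monoidal category.
No finiteness hypothesis and no fiber functor is needed.
The bound is sharp: reconstruction fails for $n=2,3,4$.
As an application, for $n\geq 5$ the rotations of the operad $\cE_n$ act on the category of all rigid $\cE_{n-1}$-monoidal categories.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper reconstructs \bit{rigid higher braided-monoidal categories} from $\cE_n$-algebras.
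Throughout, \emph{category} means $(\infty,1)$-category.
For $n\geq 2$, an \bit{$(n-1)$-monoidal category} is an $\cE_{n-1}$-algebra among small categories.\footnote{
Here $\cE_{k}$ is the operad of little $k$-disks.
The cases $n=2$ and $n=3$ are monoidal and braided-monoidal categories.
}
It is \bit{rigid} if all of its objects have left and right duals.

Ayala and Francis~\cite{sym} found that such a category has more symmetry than its definition displays.
The definition is visibly symmetric only under $\sO(n-1)\times\sO(1)$.
Nevertheless, they construct a natural action of $\Omega\sO(n)$ on each rigid $(n-1)$-monoidal category, and they predict an action of $\sO(n)$ on the collection of all of them.
There is one family of examples in which all $n$ directions are on an equal footing from the start: the dualizable modules over an $\cE_n$-algebra.
We prove that, for $n\geq 5$, every example is a full subcategory of one of these.

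Let $\cB$ be a rigid symmetric monoidal category, and let $A$ be an $\cE_n$-algebra in $\PShv(\cB)$.\footnote{
Presheaves carry the Day convolution symmetric monoidal structure.
}
The category of $A$-modules is $(n-1)$-monoidal.
The \bit{category of free modules}
\[
\Free(\cB,A)~\subset~\RMod_A\bigl(\PShv(\cB)\bigr)
\]
is the full subcategory of the modules $b\ot A$ with $b\in\cB$.
It is a rigid $(n-1)$-monoidal category.
The pairs $(\cB,A)$ form a category $\Aff_n$, and this construction is a functor
\[
\Free\colon \Aff_n\longrightarrow \Alg^{\rigid}_{n-1}(\Cat)~.
\]

\begin{example}
The following are categories of free modules.
\begin{enumerate}
\item
If $\cB=\ast$, then $A$ is an $\cE_n$-algebra in spaces, and $\Free(\ast,A)$ is the category with one object whose endomorphisms are $A$.

\item
If $A$ is the unit, then $\Free(\cB,A)=\cB$.

\item
For $R$ an $\cE_n$-algebra over a commutative ring $\Bbbk$, the category of finitely generated free $R$-modules is an example, with $\cB$ the finitely generated free $\Bbbk$-modules.
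\end{enumerate}
These examples are very special.
Every object of $\Free(\cB,A)$ comes from $\cB$, so it braids trivially with every other object.
\end{example}

Here is our main result (see Theorems~\ref{t.main},~\ref{t.embed}, and~\ref{t.sharp}).

\begin{theorem}
\label{t.intro}
Let $n\geq 5$, and let $\cR$ be a rigid $(n-1)$-monoidal category.
\begin{enumerate}
\item
The category $\cR$ is the limit of its representations by free modules:
\[
\cR\xrightarrow{~\simeq~}\limit_{\cR\to\Free(\cB,A)}\Free(\cB,A)~.
\]

\item
The following functor is fully faithful:
\[
\Alg^{\rigid}_{n-1}(\Cat)^{\op}\longrightarrow\Fun(\Aff_n,\Spaces)
~,\qquad
\cR\mapsto\Map\bigl(\cR,\Free(-)\bigr)~.
\]

\item
There is a presentably symmetric monoidal category $\cV$, an $\cE_n$-algebra $A$ in $\cV$, and a fully faithful $(n-1)$-monoidal functor
\[
\cR\hookrightarrow\RMod_A(\cV)~.
\]
\end{enumerate}
For each of $n=2,3,4$, statements {\rm(1)} and {\rm(2)} are false in general.
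\end{theorem}

The target of the functor in~(2) is defined in terms of the operad $\cE_n$ alone.
This has the following consequence, proved in~\S\ref{sec.sym}.

\begin{cor}
\label{c.intro}
For $n\geq 5$, the action of $\sO(n-1)$ on $\Alg^{\rigid}_{n-1}(\Cat)$ extends to an action of $\sO(n)$, and further to an action of the group $\Top(n)$ of homeomorphisms of $\RR^n$.
The functor $\Free$ is equivariant for these actions.
\end{cor}

The main step toward Theorem~\ref{t.intro} makes no mention of duals.
Let $S$ be a set of objects of $\cR$, and let $U$ be a finite set.
We form a category $\cR_U$ from $\cR$ by freely making each object in $S$ central, in $U$ independent ways (Definition~\ref{d.res}).
Doing so destroys the braidings of these objects.
The next result (restated, and proved, as Theorem~\ref{t.descent}) recovers them by letting $U$ vary.

\begin{prop}
\label{p.intro}
For $n\geq 5$, each $(n-1)$-monoidal category $\cR$ is the limit of the categories $\cR_U$, as $U$ ranges over the nonempty finite subsets of $\NN$.
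\end{prop}

\begin{remark}
Classical Tannaka duality~\cite{deligne} recovers a rigid symmetric tensor category from its fiber functors to modules over commutative rings.
It applies only when such functors exist, which in characteristic zero is a growth condition.
In Theorem~\ref{t.intro} the symmetric monoidal base $\cB$ is allowed to vary, so the theorem has no content for symmetric $\cR$.
What it says is that the failure of $\cR$ to be symmetric is entirely accounted for by $\cE_n$-algebras.
The closest earlier statement known to us is Lurie's~\cite[\S4.8.5]{HA}: an $\cE_n$-algebra can be recovered from its $(n-1)$-monoidal category of modules, and categories of modules are recognized by the property that the unit generates.
We use that result in~\S\ref{sec.affine}.
In the opposite direction, Calaque--Pantev--To\"en--Vaqui\'e--Vezzosi~\cite{cptvv} construct higher braided deformations of perfect complexes on a derived stack from local deformations of algebras.
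\end{remark}

\begin{remark}
By the 1-dimensional tangle hypothesis of Ayala--Francis~\cite{tangle}, the morphism spaces of the free rigid $(n-1)$-monoidal category on one object are spaces of framed tangles in $\RR^{n-1}\times[0,1]$.
So, for $n\geq 5$, Theorem~\ref{t.intro}(3) supplies a dualizable module over an $\cE_n$-algebra such that the spaces of maps between tensor products of it and its dual are exactly these spaces of tangles.
One can picture a morphism in $\cR_U$ as a tangle from which some segments have been removed.
This picture comes from the punctured knots of Goodwillie--Weiss embedding calculus (\cite{weiss},~\cite{gk}), and it motivated Definition~\ref{d.res}.
Our proofs use neither the tangle hypothesis nor embedding calculus.
\end{remark}

\begin{remark}
We record what is not proved here.
The embedding in Theorem~\ref{t.intro}(3) is not claimed to preserve colimits or linear structures that $\cR$ may have.
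We do not determine whether statement~(3) holds for $n\leq 4$.
In Corollary~\ref{c.intro}, we compare only with the factor $\sO(n-1)$ of the action of $\sO(n-1)\times\sO(1)$ in~\cite{sym}, and we do not compare the resulting action of $\Omega\sO(n)$ with the one constructed there.
\end{remark}

\subsection{The case of Picard groupoids}

Suppose all objects and morphisms of $\cR$ are invertible.
Then $\cR\simeq\Omega^{n-1}X$ for a pointed $(n-2)$-connected space $X$.
If $X$ is $(n-1)$-connected, then $\cR\simeq\Free(\ast,\Omega^nX)$.
In general, the joins $X\star U$ with nonempty finite sets are $(n-1)$-connected, and Hopkins~\cite{hopkins} showed that a simply connected space $X$ is the limit of these joins.
So $\cR$ is a limit of categories of free modules.

Hopkins's resolution is the model for ours.
It makes each object isomorphic to the unit, which loses information as soon as there are non-invertible objects.
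Making objects central is the replacement for this step.

\subsection{The bound $n\geq 5$}

The tensor products of two objects of $\cR$ are parametrized by $\cE_{n-1}(2)\simeq S^{n-2}$.
This family determines classes in $\pi_{n-3}$ of the morphism spaces of $\cR$, and these classes vanish in each category of free modules.
For $n\geq 5$, killing them does not alter fundamental groups of morphism spaces, and the Blakers--Massey theorem controls the process.
For $n=4$ they lie in fundamental groups, where the normal subgroup they generate can contain a perfect group.
A perfect group that has been killed is never recovered by a limit.

\begin{notation}
The following notation is in force throughout.
\begin{itemize}
\item
We put $m:=n-1$.

\item
$\Cat$ is the category of small categories, with its Cartesian symmetric monoidal structure.
The space of objects of $\cC$ is $\Obj(\cC)$.
Large categories, such as $\Aff_n$, are regarded as small in a larger universe.

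\item
$\Alg_m(\cX)$ is the category of $\cE_m$-algebras in $\cX$.
The free $\cE_m$-algebra on $Z$ is $\FF_m(Z)$, and the free commutative algebra is $\Sym(Z)$.

\item
$\PP_+$ is the poset of finite subsets of $\NN$, and $\PP\subset\PP_+$ consists of the nonempty ones.

\item
A map between spaces is \bit{$k$-connected} if all of its fibers are $(k-1)$-connected.
For $k$ a real number, this means $\lceil k\rceil$-connected.
\end{itemize}
\end{notation}

\section{Categories of free modules}

In this section $m\geq 1$ is arbitrary.

\subsection{Central actions}

Let $\cX$ be one of the Cartesian closed categories $\Spaces$, $\PShv(\bDelta)$, or $\Cat$.
Let $\Mod(\cX)$ be the category whose objects consist of a commutative monoid in $\cX$ and a module over it.
Give it the Cartesian symmetric monoidal structure.

\begin{definition}
The category of \bit{pairs} in $\cX$ is
\[
\Pair(\cX)~:=~\Alg_m\bigl(\Mod(\cX)\bigr)~.
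\]
\end{definition}

An $\cE_m$-algebra among commutative monoids is just a commutative monoid.
So a pair $(Y,Q)$ consists of a commutative monoid $Y$, its \bit{base}, together with an $\cE_m$-algebra $Q$ in the symmetric monoidal category $(\Mod_Y,\ot_Y)$ of $Y$-modules in $\cX$.
Its \bit{unit} is the map of $\cE_m$-algebras
\[
Y\longrightarrow Q~,\qquad y\mapsto y\cdot\uno~.
\]

\begin{observation}
\label{o.pairs}
\begin{enumerate}
\item[]

\item
Pairs are the algebras over an operad $\cO$ with two colors, namely the tensor product of $\cE_m$ with the operad for a commutative algebra and a module.
In particular, $\Pair(\cX)$ is presentable, and its sifted colimits are computed in $\cX$ (\cite[\S3.2.3]{HA}).

\item
The functor $(Y,Q)\mapsto Q$ to $\Alg_m(\cX)$ has the left adjoint $Q\mapsto(\ast,Q)$.
The functor $(Y,Q)\mapsto Y$ has the left adjoint $Y\mapsto(Y,Y)$ and the right adjoint $Y\mapsto(Y,\ast)$.

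\item
Base change is symmetric monoidal and preserves colimits.
So the free pair on generators $T$ for the base and $Z$ for the algebra is
\[
\bigl(\Sym(T)\,,\,\Sym(T)\times\FF_m(Z)\bigr)~.
\]

\item
The localization $\PShv(\bDelta)\to\Cat$ preserves finite products~\cite{rezk}.
It therefore induces a localization
\[
\Fun\bigl(\bDelta^{\op},\Pair(\Spaces)\bigr)\simeq\Pair\bigl(\PShv(\bDelta)\bigr)\longrightarrow\Pair(\Cat)~.
\]
\end{enumerate}
\end{observation}

\subsection{Duals in the base}

Let $T$ be a set.
Let $\cB_T$ be the rigid symmetric monoidal category freely generated by $T$.\footnote{
It exists by the adjoint functor theorem.
The 1-dimensional cobordism hypothesis identifies it with a category of $T$-labeled bordisms, but we do not use this.
}
A symmetric monoidal functor out of $\cB_T$ is the same as a $T$-indexed family of dualizable objects.
The next result says that a central object that has a dual has a central dual.

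\begin{lemma}
\label{l.duals}
Put $Y=\Sym(T)$.
Let $(Y,\cQ)$ be a pair in $\Cat$ such that $t\cdot\uno\in\cQ$ has duals for each $t\in T$.
Then the functor $\cQ\to\cB_T\ot_Y\cQ$ is an equivalence.
\end{lemma}

\begin{proof}
Being dualizable is a property of an object.
So $Y\to\cB_T$ is an epimorphism of commutative algebras, which is to say $\cB_T\ot_Y\cB_T\simeq\cB_T$.
Consequently, it suffices to show that the $Y$-module $\cQ$ is the restriction of a $\cB_T$-module.

Regard $\Mod_Y$ as a closed symmetric monoidal $(\infty,2)$-category, with internal hom $\Fun_Y$.
Each $t\in T$ is an endomorphism of the unit $Y$.
It thus determines an endomorphism $t_\cM$ of each $Y$-module $\cM$, naturally in $\cM$.
Consider the full subcategory
\[
\cL~\subset~\Mod_Y
\]
of those $\cM$ for which every $t_\cM$ has a right adjoint $r_\cM$ in $\Mod_Y$.
It contains $\cQ$, because multiplication by a dual of $t\cdot\uno$ is such an adjoint.
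Say that a morphism $F\colon\cM\to\cN$ in $\cL$ is \emph{adjointable} if, for each $t$, the mate $Fr_\cM\to r_\cN F$ of the naturality square is invertible.
This condition does not depend on the choices of adjoints, and it is closed under composition.

\medskip
\noindent{\bf Every morphism in $\cL$ is adjointable.}
Let $\cD=\Fun_Y(\cN,\cN)$, an associative algebra in $\Mod_Y$ that acts on $\cN$.
Factor $F$ as
\[
\cM\simeq Y\ot_Y\cM\longrightarrow\cD\ot_Y\cM\longrightarrow\cN~,
\]
where the first morphism is induced by the unit of $\cD$ and the second is $\cD$-linear.
Naturally in a $Y$-module $\cK$, the endomorphism $t_{\cK\ot_Y\cM}$ is $\id_\cK\ot t_\cM$.
It therefore has the right adjoint $\id_\cK\ot r_\cM$, and this adjunction is natural in $\cK$.
So the middle term lies in $\cL$, and the first morphism is adjointable.
Naturally in a $\cD$-module $\cK$, the endomorphism $t_\cK$ is the action of the object $t_\cN\in\cD$.
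The action of $r_\cN\in\cD$ is right adjoint to it, and this adjunction is natural for $\cD$-linear functors.
So the second morphism is adjointable as well.

\medskip
\noindent{\bf The subcategory $\cL$ is a symmetric monoidal localization.}
A natural transformation whose components have right adjoints, and whose naturality squares have invertible mates, has a right adjoint in the $(\infty,2)$-category of diagrams (\cite[\S4]{haugseng}).
By the previous step, this applies to the endomorphism $t$ of any diagram in $\cL$.
Limits and colimits are 2-functorial in the diagram, so $\cL$ is closed under both.
By the reflection theorem~\cite{rs}, the inclusion of $\cL$ has a left adjoint $L$.
For each $\cK$, the 2-functor $\Fun_Y(\cK,-)$ carries $t_\cM$ to $t_{\Fun_Y(\cK,\cM)}$, so it preserves $\cL$.
Therefore $L$ is compatible with $\ot_Y$ in the sense of~\cite[2.2.1.9]{HA}.
It follows that $Y':=L(Y)$ is a commutative $Y$-algebra, and that each object of $\cL$ is the restriction of a $Y'$-module.

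\medskip
\noindent{\bf Conclusion.}
Because $Y'\in\cL$, evaluation at the unit is an equivalence $\Fun_Y(Y',Y')\to Y'$.
Its inverse is the monoidal functor given by multiplication, which carries $t$ to $t_{Y'}$.
So each $t$ is dualizable in $Y'$, and $Y\to Y'$ factors through $\cB_T$.
As $\cQ\in\cL$ is a $Y'$-module, it is a $\cB_T$-module.
\end{proof}

\subsection{Recognizing free modules}
\label{sec.affine}

We use the following result of Lurie.
It is obtained from \cite[4.8.5.8, 4.8.5.11, 4.8.5.16]{HA} by passing to $\cE_m$-algebras and applying Dunn's additivity~\cite[5.1.2.2]{HA}.

\begin{theorem}[\cite{HA}]
\label{t.lurie}
Consider the assignment $(\cV,A)\mapsto\bigl(\cV,\RMod_A(\cV)\bigr)$, where $\cV$ is a presentably symmetric monoidal category and $A$ is an $\cE_{m+1}$-algebra in $\cV$.
It is a fully faithful functor to the category of those $(\cV,\cC)$ in which $\cC$ is an $\cE_m$-algebra among presentable $\cV$-modules.
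An object $(\cV,\cC)$ lies in its image if and only if the right adjoint $G$ of the unit $\cV\to\cC$ has the following properties:
it is conservative, it preserves colimits, and the canonical maps $v\ot G(c)\to G(v\cdot c)$ are equivalences.
\end{theorem}

\begin{definition}
An object of $\Aff_n$ is a small rigid symmetric monoidal category $\cB$ together with an $\cE_n$-algebra $A$ in $\PShv(\cB)$.
A morphism $(\cB,A)\to(\cB',A')$ is a symmetric monoidal functor $f\colon\cB\to\cB'$ together with a map of $\cE_n$-algebras $f_!A\to A'$.
More precisely, $\Aff_n$ is the coCartesian unstraightening of $\cB\mapsto\Alg_n\bigl(\PShv(\cB)\bigr)$.
\end{definition}

\begin{prop}
\label{p.affine}
The functor
\[
\Aff_n\longrightarrow\Pair(\Cat)~,\qquad(\cB,A)\mapsto\bigl(\cB,\Free(\cB,A)\bigr)~,
\]
is fully faithful.
Its image consists of the pairs whose base is rigid and whose unit is essentially surjective.
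\end{prop}

\begin{proof}
The modules $b\ot A$ corepresent the functors given by evaluation at $b\in\cB$.
These functors preserve colimits and are jointly conservative.
Hence
\[
\PShv\bigl(\Free(\cB,A)\bigr)~\simeq~\RMod_A\bigl(\PShv(\cB)\bigr)~.
\]
Formation of presheaves is a symmetric monoidal functor to presentable categories.
It identifies morphisms between small pairs with those morphisms between the associated presentable pairs that preserve representable objects.
For the pairs at hand, a morphism that preserves representables in the base also preserves free modules on representables.
Full faithfulness now follows from Theorem~\ref{t.lurie}.

Let $(\cB,\cQ)$ be a pair with rigid base and essentially surjective unit.
The right adjoint $G\colon\PShv(\cQ)\to\PShv(\cB)$ is restriction along the unit, so it preserves colimits and is conservative.
The map $v\ot G(c)\to G(v\cdot c)$ is an equivalence for dualizable $v$, hence for representable $v$, and hence, by taking colimits, for all $v$.
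By Theorem~\ref{t.lurie}, we have $\PShv(\cQ)\simeq\RMod_A(\PShv(\cB))$ for an $\cE_n$-algebra $A$.
This equivalence carries $\cQ$ onto $\Free(\cB,A)$.
\end{proof}

\section{Central resolutions}

Fix a set $S$.
We regard sets as discrete objects of $\cX$.

\begin{definition}
\label{d.res}
Let $N$ be an $\cE_m$-algebra in $\cX$ equipped with a map $S\to N$.
For $U$ a finite set, define a pair as the pushout in $\Pair(\cX)$
\[
(Y_U,N_U)~:=~(\ast,N)\coprod_{(\ast,\,\FF_m(S\times U))}\bigl(\Sym(S\times U),\Sym(S\times U)\bigr)~.
\]
The two maps are determined by $S\times U\to S\to N$ and by the inclusion of generators.
The \bit{central resolution} of $N$ is the functor $\PP_+\to\Alg_m(\cX)$ given by $U\mapsto N_U$.
\end{definition}

\begin{observation}
\label{o.res}
A morphism $(Y_U,N_U)\to(Y,Q)$ consists of a map of $\cE_m$-algebras $\varphi\colon N\to Q$ and, for each $(s,u)\in S\times U$, a lift of $\varphi(s)$ along the unit $Y\to Q$.
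Also, $Y_U\simeq\Sym(S\times U)$ and $N_\emptyset\simeq N$.
\end{observation}

The goal of this section is the following result.

\begin{theorem}
\label{t.descent}
Let $m\geq 4$.
Let $\cR$ be an $m$-monoidal category with a map $S\to\cR$.
Each functor $\cR\to\cR_U$ is essentially surjective, and the $m$-monoidal functor
\[
\cR\longrightarrow\limit_{U\in\PP}\cR_U
\]
is an equivalence.
\end{theorem}

The morphism spaces of $\cR_U$ are built from configuration spaces by colimits, then fiber products, then colimits again.
We isolate a connectivity estimate that survives all three steps.

\subsection{Convergent diagrams}

A cube of spaces is \bit{$k$-Cartesian} if the map from its initial vertex to the limit of the other vertices is $k$-connected.
It is \bit{$k$-coCartesian} if the map to its final vertex from the colimit of the other vertices is $k$-connected.
We use Goodwillie's higher Blakers--Massey theorems in the following form.

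\begin{theorem}[{\cite[Theorems 2.5 and 2.6]{calc2}}]
\label{t.bm}
Let $X$ be a $d$-cube of spaces, and let $\kappa(1)\leq\dots\leq\kappa(d)$ be integers.
Let $\mu$ be the minimum of $\sum_i\kappa(d_i)$ over the ways of writing $d=\sum_id_i$ as a sum of positive integers.
\begin{enumerate}
\item
If each $e$-dimensional face of $X$ is $\kappa(e)$-coCartesian for $1\leq e\leq d$, then $X$ is $(\mu-d+1)$-Cartesian.
\item
If each $e$-dimensional face of $X$ is $\kappa(e)$-Cartesian for $1\leq e\leq d$, then $X$ is $(\mu+d-1)$-coCartesian.
\end{enumerate}
\end{theorem}

\begin{terminology}
Let $X\colon\PP_+\to\Spaces$ be a functor.
For $d\geq 1$, a \bit{$d$-face} of $X$ is a cube
\[
(D'\subset D)\longmapsto X(U_0\cup D')~,
\]
where $U_0,D\in\PP_+$ are disjoint and $|D|=d$.
For $k\geq 1$, we say $X$ is \bit{$k$-convergent} if, for all $d\geq 1$, each $d$-face is $(\frac d2+k)$-Cartesian.
\end{terminology}

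The idea of using an estimate that is preserved under passage between Cartesian and coCartesian forms is due to Dundas~\cite{dundas}, who works with slope $1$ where we need slope $\frac12$.

\begin{lemma}
\label{l.conv}
Let $k\geq 1$.
\begin{enumerate}
\item
A functor $X$ is $k$-convergent if and only if, for all $d\geq 1$, each $d$-face is $(\frac{3d}2+k-1)$-coCartesian.

\item
A colimit of $k$-convergent functors is $k$-convergent.

\item
If $X$ and $X'$ are $k$-convergent and $Z$ is $(k+1)$-convergent, then each fiber product $X\times_ZX'$ is $k$-convergent.

\item
If $X$ is $k$-convergent, then each map $X(U)\to X(U')$ is $2$-connected, and $X$ is a coproduct of $k$-convergent functors with connected values.

\item
If $X$ is $k$-convergent, then $X(\emptyset)\to\limit_{U\in\PP}X(U)$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Theorem~\ref{t.bm} to a $d$-face.
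If $\kappa(e)=\lceil\frac{3e}2+k-1\rceil$, then $\mu\geq\frac{3d}2+k-1$ because $k-1\geq0$.
So $\mu-d+1\geq\frac d2+k$.
If $\kappa(e)=\lceil\frac e2+k\rceil$, then $\mu\geq\frac d2+k$.
So $\mu+d-1\geq\frac{3d}2+k-1$.

(2) This follows from~(1), since a colimit of $c$-connected maps is $c$-connected.

(3) Limits commute with fiber products.
A map between fiber products is $c$-connected if it is $c$-connected on the two factors and $(c+1)$-connected on the base.

(4) The first claim is the case $d=1$ of the definition.
It implies that $\pi_0X$ is constant, which gives the decomposition.
The condition in~(1) passes to each summand.

(5) The limit over $\PP$ is the sequential limit, over $d$, of the limits over the nonempty subsets of $\{0,\dots,d-1\}$.
The map from $X(\emptyset)$ to the $d$-th term is $(\frac d2+k)$-connected.
\end{proof}

\subsection{The case of spaces}

\begin{lemma}
\label{l.spaces}
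Let $m\geq 4$.
For each $\cE_m$-algebra $N$ in $\Spaces$ with a map $S\to N$, the functor $U\mapsto N_U$ is $2$-convergent.
\end{lemma}

\begin{proof}
\noindent{\bf Reduction to free algebras.}
The category of $\cE_m$-algebras under $\FF_m(S)$ is generated under sifted colimits by the algebras $\FF_m(Z)$, for $Z$ a set containing $S$.
By Observation~\ref{o.pairs}(1), the functor $N\mapsto N_U$ to spaces preserves sifted colimits.
By Lemma~\ref{l.conv}(2), we may assume $N=\FF_m(Z)$.

\medskip
\noindent{\bf A formula for $N_U$.}
Name the two colors of the operad $\cO$ as $b$, for the base, and $a$, for the algebra.
Observation~\ref{o.pairs}(3) identifies the spaces of operations of $\cO$.
The category of unary operations is $\{b\to a\}$.
The space of operations with output $a$ and with inputs indexed by a finite set $P$, exactly the subset $P'\subset P$ of which has color $a$, is $\cE_m(P')$.
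Precomposing with $b\to a$ at $i\in P'$ inserts the unit.
That is, it is homotopic to the map $\cE_m(P')\to\cE_m(P'\smallsetminus i)$ that forgets a disk.

By Observation~\ref{o.res}, the pair $(Y_U,N_U)$ is the free $\cO$-algebra on the functor $\{b\to a\}\to\Spaces$ given by the arrow $S\times U\to Z$.
By the formula for free algebras (\cite[\S3.1.3]{HA}),
\[
N_U~\simeq~\coprod_{p\geq0}\Phi_p(U)_{h\Sigma_p}~.
\]
Here $\Phi_p(U)$ is the colimit over $\{b\to a\}^p$ of the $p$-fold external product of this arrow, weighted by the spaces of operations just described.

The arrow $S\times U\to Z$ is a coproduct of arrows $U\to\ast$, one for each element of $S$, and arrows $\emptyset\to\ast$, one for each element of $Z\smallsetminus S$.
Let $W(a)\to W(b)$ be a weight.
The weighted colimit of $\emptyset\to\ast$ is $W(a)$.
The weighted colimit of $U\to\ast$ is the pushout of
\[
W(a)\longleftarrow W(a)\times U\longrightarrow W(b)\times U~.
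\]
This is a colimit over the poset $U^{\triangleleft}$, obtained from the set $U$ by adjoining a minimum.
Apply this in each of the $p$ variables, and put $P=\{1,\dots,p\}$.
We find that $\Phi_p$ is a coproduct, indexed by $Z^p$, of functors of the form
\[
\Phi(U)~=~\colim_{c\in(U^{\triangleleft})^I}\cE_m\bigl(P\smallsetminus\supp(c)\bigr)~.
\]
Here $I\subset P$ is the set of coordinates that lie in $S$, and $\supp(c)\subset I$ is the set of coordinates at which $c$ lies in $U$.
By Lemma~\ref{l.conv}(2), it suffices to show that each such $\Phi$ is $2$-convergent.

\medskip
\noindent{\bf Homology of the faces.}
For $J\subset I$, let $K_J$ be the total cofiber of the cube of integral chain complexes
\[
(J'\subset J)\longmapsto\sC_\ast\,\cE_m(P\smallsetminus J')~.
\]
By Cohen's computation~\cite{cohen}, the homology of $\cE_m(P)$ is a direct sum over the partitions of $P$, in which a block of size $r$ contributes degree $(r-1)(m-1)$.
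Forgetting the disk $i$ is zero on the summands in which $\{i\}$ is not a block.
It carries the sum of the remaining summands isomorphically onto $\sH_\ast\,\cE_m(P\smallsetminus i)$, by deleting that block.
Therefore, for $j=|J|$, the homology of $K_J$ is the $j$-fold suspension of the sum over those partitions in which no element of $J$ forms a block by itself.
For such a partition, $\sum(r-1)\geq\lceil j/2\rceil$.
Since $m-1\geq3$, the homology of $K_J$ vanishes in degrees below
\[
h(j)~:=~j+3\lceil j/2\rceil~.
\]

Filter the poset $(U^{\triangleleft})^I$ by the cardinality of the support.
The elements below $c$ form the cube of subsets of $\supp(c)$.
So $\sC_\ast\Phi(U)$ has a finite filtration, natural in $U$, with associated graded
\[
\bigoplus_{J\subset I}\ZZ[U^J]\ot K_J~.
\]
Consider a $d$-face, determined by $U_0$ and $D$.
On this face, the total cofiber of $U\mapsto\ZZ[U^J]$ is the free abelian group on those maps $J\to U_0\cup D$ whose image contains $D$.
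It is zero unless $|J|\geq d$.
As $h$ is increasing, the total cofiber of this face of $\sC_\ast\Phi$ has no homology in degrees below $h(d)$.

\medskip
\noindent{\bf Connectivity of the faces.}
The spaces $\cE_m(P')$ are simply connected.
A colimit of simply connected spaces over a poset with a minimum is simply connected.
So each $\Phi(U)$ is simply connected, as is the colimit of each face with its final vertex removed.
By the relative Hurewicz theorem, each $d$-face of $\Phi$ is $(h(d)-1)$-coCartesian.
Finally,
\[
h(d)-1~\geq~\tfrac{3d}2+1\qquad\text{for all }d\geq1~.
\]
Indeed, $h(1)-1=3$, and $h(d)-1\geq\frac{5d}2-1\geq\frac{3d}2+1$ for $d\geq2$.
By Lemma~\ref{l.conv}(1), the functor $\Phi$ is $2$-convergent.
\end{proof}

\subsection{The case of categories}

We recall how to compute the localization $\PShv(\bDelta)\to\Cat$.
It first carries a simplicial space $X$ to the Segal space $\Seg(X)$ that it freely generates, and then completes.
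\begin{itemize}
\item
The necklace formula of Barkan--Steinebrunner~\cite{bs}, after Dugger--Spivak, states that, naturally in $X$,
\begin{equation}
\label{e.nec}
\Seg(X)_0\simeq X_0
\qquad\text{and}\qquad
\Seg(X)_1\simeq\colim_{\nu\in\Nec^{\op}}\Map(\nu,X)~.
\end{equation}
Here $\Nec$ is the category of necklaces $\nu=\Delta^{q_1}\vee\dots\vee\Delta^{q_r}$, and
\[
\Map(\nu,X)\simeq X_{q_1}\times_{X_0}\dots\times_{X_0}X_{q_r}~.
\]

\item
Completion of a Segal space $W$ is fully faithful and essentially surjective.
The space of objects of the completion is the geometric realization of the simplicial subspace $W^{\sf iso}\subset W$ of strings of equivalences (\cite[\S14]{rezk}).
Each $W_q^{\sf iso}$ is a union of components of $W_q$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t.descent}]
Let $X$ be the complete Segal space of $\cR$, so that $X_q=\Map([q],\cR)$.
It is a simplicial $\cE_m$-algebra under the constant simplicial set $S$.
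Its central resolution in $\PShv(\bDelta)$ is computed levelwise: $(X_U)_q=(X_q)_U$.
By Observation~\ref{o.pairs}(4), the category $\cR_U$ is the completion of
\[
W(U)~:=~\Seg(X_U)~.
\]

By Lemma~\ref{l.spaces}, each functor $U\mapsto(X_U)_q$ is $2$-convergent.
In particular, $W_0$ is $2$-convergent.
By Lemma~\ref{l.conv}(3) and induction on the length of a necklace $\nu$, the functor $U\mapsto\Map(\nu,X_U)$ is $1$-convergent.
By~(\ref{e.nec}) and Lemma~\ref{l.conv}(2), the functor $W_1$ is $1$-convergent.
By the Segal condition and Lemma~\ref{l.conv}(3), so is each $W_q$.

For objects $x,y\in\cR$, the space of morphisms between their images in $\cR_U$ is the fiber of $W_1(U)\to W_0(U)\times W_0(U)$ over $(x,y)$.
Lemma~\ref{l.conv}(5), applied to $W_0$ and $W_1$, shows that $\cR\to\limit_{\PP}\cR_U$ is fully faithful.

By Lemma~\ref{l.conv}(4), the maps $W_q(\emptyset)\to W_q(U)$ are $2$-connected.
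So $\cR\to\cR_U$ is essentially surjective, and it is $1$-connected on morphism spaces.
It is therefore an equivalence on homotopy categories.
Consequently, the bijection $\pi_0W_q(\emptyset)\cong\pi_0W_q(U)$ matches up the components that consist of strings of equivalences.
By Lemma~\ref{l.conv}(2) and~(4), each $W_q^{\sf iso}$ is $1$-convergent, and hence so is
\[
U\longmapsto\bigl|W^{\sf iso}_\bullet(U)\bigr|\simeq\Obj(\cR_U)~.
\]
By Lemma~\ref{l.conv}(5), the functor $\cR\to\limit_\PP\cR_U$ is an equivalence on spaces of objects.
Being fully faithful and essentially surjective, it is an equivalence.
\end{proof}

\section{Proof of main results}

We now deduce Theorem~\ref{t.intro} and Corollary~\ref{c.intro}.

\subsection{Reconstruction}

For $\cR$ a rigid $(n-1)$-monoidal category, consider the functor
\[
h_\cR\colon\Aff_n\longrightarrow\Spaces~,\qquad(\cB,A)\mapsto\Map_{\Alg_{n-1}(\Cat)}\bigl(\cR,\Free(\cB,A)\bigr)~.
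\]
Let $\Aff_n^{\cR/}\to\Aff_n$ be the left fibration that it classifies.

\begin{theorem}
\label{t.main}
Let $n\geq5$.
For each rigid $(n-1)$-monoidal category $\cR$, there is an initial functor $\PP\to\Aff_n^{\cR/}$, and the canonical functor
\[
\cR\longrightarrow\limit\Bigl(\Aff_n^{\cR/}\to\Aff_n\xrightarrow{\Free}\Alg_{n-1}(\Cat)\Bigr)
\]
is an equivalence.
Moreover, the functor $\cR\mapsto h_\cR$ is fully faithful.
\end{theorem}

\begin{proof}
Choose a set $S$ of objects of $\cR$ that meets every equivalence class.
Form the central resolution of $\cR$.
The generator $(s,u)$ of $Y_U$ acts on the unit of $\cR_U$ to give the image of $s$, which has duals.
By Lemma~\ref{l.duals}, base change along $Y_U\to\cB_{S\times U}$ does not change $\cR_U$.
So this base change defines a functor
\[
\PP\longrightarrow\Pair(\Cat)^{(\ast,\cR)/}~,\qquad U\mapsto P_U:=(\cB_{S\times U},\cR_U)~.
\]
By Theorem~\ref{t.descent}, each object of $\cR_U$ is equivalent to the image of some $s\in S$.
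Because $U$ is nonempty, the unit of $P_U$ is therefore essentially surjective.
By Proposition~\ref{p.affine} and Observation~\ref{o.pairs}(2), the functor $U\mapsto P_U$ factors through the full subcategory
\[
\Aff_n^{\cR/}~\subset~\Pair(\Cat)^{(\ast,\cR)/}~.
\]

We show that the resulting functor is initial.
Let $\cR\xrightarrow{\varphi}\cQ=\Free(\cB,A)$ be an object of $\Aff_n^{\cR/}$.
Consider the space
\[
E~:=~\prod_{s\in S}\Obj(\cB)\underset{\Obj(\cQ)}\times\{\varphi(s)\}~.
\]
It is nonempty, because $\cB\to\cQ$ is essentially surjective and $S$ is a set.
As $\cB$ is rigid, Observation~\ref{o.res} identifies the space of morphisms from $P_U$ to $(\cB,\cQ)$ under $\cR$ with $E^U$, naturally in $U$.
By Quillen's Theorem~A (\cite[4.1.3.1]{HTT}), we must show that
\[
\colim_{U\in\PP^{\op}}E^U
\]
is contractible.
This colimit is the join of countably many copies of $E$.
It is contractible because a join of $d$ nonempty spaces is $(d-2)$-connected.

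The limit in the statement is therefore $\limit_{\PP}\cR_U$, which is $\cR$ by Theorem~\ref{t.descent}.
Lastly, for $\cR'$ another rigid $(n-1)$-monoidal category,
\[
\Map(h_\cR,h_{\cR'})
~\simeq~
\limit_{\Aff_n^{\cR/}}\Map\bigl(\cR',\Free(\cB,A)\bigr)
~\simeq~
\Map(\cR',\cR)~.
\qedhere
\]
\end{proof}

\subsection{Modules over a single algebra}

\begin{theorem}
\label{t.embed}
Let $n\geq5$.
Each rigid $(n-1)$-monoidal category $\cR$ admits a fully faithful $(n-1)$-monoidal functor to $\RMod_A(\cV)$, for some $\cE_n$-algebra $A$ in some presentably symmetric monoidal category $\cV$.
\end{theorem}

\begin{proof}
Keep the notation of the preceding proof.
Consider the two coCartesian fibrations over $\PP$ classified by
\[
U\mapsto\PShv(\cB_{S\times U})
\qquad\text{and}\qquad
U\mapsto\PShv(\cR_U)~,
\]
with transition functors given by left Kan extension.
Let $\cV$ and $\cC$ be their respective categories of all sections.
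These categories are presentable, and colimits in them are computed fiberwise.
Taking sections preserves finite products of diagrams.
So the fiberwise tensor products make $\cV$ a presentably symmetric monoidal category, and they make $\cC$ an $\cE_{n-1}$-algebra among presentable $\cV$-modules.

The units $\PShv(\cB_{S\times U})\to\PShv(\cR_U)$ form a functor over $\PP$ that preserves coCartesian morphisms.
Their fiberwise right adjoints thus assemble as a right adjoint over $\PP$ (\cite[\S7.3.2]{HA}).
So the right adjoint of $\cV\to\cC$ is computed fiberwise.
In each fiber it has the three properties of Theorem~\ref{t.lurie}, by the proof of Proposition~\ref{p.affine}.
It therefore has these properties itself, and $\cC\simeq\RMod_A(\cV)$ for an $\cE_n$-algebra $A$ in $\cV$.

The required functor is the composite
\[
\cR~\simeq~\limit_{U\in\PP}\cR_U~\hookrightarrow~\limit_{U\in\PP}\PShv(\cR_U)~\hookrightarrow~\cC~.
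\]
The first arrow is a limit of Yoneda embeddings, and the second is the inclusion of the coCartesian sections.
Both are fully faithful and $(n-1)$-monoidal.
\end{proof}

\subsection{Symmetries}
\label{sec.sym}

\begin{proof}[Proof of Corollary~\ref{c.intro}]
The group $\Top(n)$ acts on the operad $\cE_n$, extending the linear action of $\sO(n)$ (\cite[\S5.4.2]{HA}).
So it acts on $\Aff_n$, and thereby on $\Fun(\Aff_n,\Spaces)$.
By Theorem~\ref{t.main}, the functor $h$ identifies $\Alg^{\rigid}_{n-1}(\Cat)^{\op}$ with a full subcategory of the latter.
An action of a group restricts to a full subcategory as soon as one element in each path component of the group preserves that subcategory.

Dunn's equivalence $\cE_{n-1}\ot\cE_1\to\cE_n$ is $\sO(n-1)$-equivariant.
The functor of Theorem~\ref{t.lurie} is obtained by applying $\Alg_{n-1}$ to a symmetric monoidal functor.
So $\Free$ is $\sO(n-1)$-equivariant, and hence so is $h$.
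In particular, $\sO(n-1)$ preserves the image of $h$, and it acts there in the standard way.
By Kirby's stable homeomorphism theorem~\cite{kirby}, the group $\sO(n-1)$ meets every path component of $\Top(n)$.
This gives the action.

By construction, the pairing $\bigl(\cR,(\cB,A)\bigr)\mapsto h_\cR(\cB,A)$ is $\Top(n)$-invariant.
The functor $\Free$ represents this pairing, so it is equivariant by the Yoneda lemma.
\end{proof}

\subsection{The cases $n\leq4$}

For objects $V$ and $W$ of an $m$-monoidal category $\cR$, their tensor products form a map
\[
\sigma_{V,W}\colon S^{m-1}\simeq\cE_m(2)\longrightarrow\Obj(\cR)~.
\]

\begin{observation}
\label{o.null}
In a category of free modules, each $\sigma_{V,W}$ is homotopic to a constant map.
Indeed, $V$ and $W$ lift along the $m$-monoidal functor $\cB\to\Free(\cB,A)$, and $\cB$ is symmetric monoidal.
\end{observation}

\begin{observation}
\label{o.perfect}
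Let $G$ be a perfect group, and let $\sB G\to\limit_iZ_i$ be a map to a limit of spaces.
If each of the maps $\sB G\to Z_i$ is trivial on $\pi_1$, then so is the map to the limit.
Indeed, the plus construction $\sB G\to\sB G^+$ is an epimorphism of spaces, along which a map extends if and only if it is trivial on $\pi_1$ (\cite{hh}).
So the spaces of extensions to the $Z_i$ are contractible, and hence so is their limit.
\end{observation}

\begin{theorem}
\label{t.sharp}
For each $n\in\{2,3,4\}$, there is a rigid $(n-1)$-monoidal category that admits no fully faithful $(n-1)$-monoidal functor to a limit of categories of free modules.
\end{theorem}

\begin{proof}
In each case we exhibit $\cR$, and we derive a contradiction from a fully faithful $m$-monoidal functor $\cR\to\limit_i\cQ_i$ in which each $\cQ_i$ is a category of free modules.

\medskip
\noindent{\bf Case $n=2$.}
Let $\cR$ be a nontrivial perfect group $G$, regarded as a discrete monoidal category.
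Write $\Pic$ for the group of invertible objects.
By Observation~\ref{o.null}, each $\pi_0\Pic(\cQ_i)$ is abelian.
So each map $\sB G\to\sB\Pic(\cQ_i)$ is trivial on $\pi_1$.
By Observation~\ref{o.perfect}, the homomorphism $G\to\pi_0\Pic(\limit_i\cQ_i)$ is trivial.
This contradicts full faithfulness.

\medskip
\noindent{\bf Construction for $n=3,4$.}
If $m=2$, let $\cW$ be the category of finite-dimensional complex vector spaces.
If $m=3$, let $\cW$ be the $(2,1)$-category of finite semisimple $\CC$-linear categories, linear functors, and natural isomorphisms.
In either case $\cW$ is symmetric monoidal and semiadditive, and $\Pic(\cW)\simeq K(\CC^\times,m-1)$, where $\CC^\times$ is discrete.

Fix $q\in\CC^\times$ with $q\neq1$.
The product of the two fundamental classes, followed by the homomorphism $\ZZ\to\CC^\times$ that sends $1$ to $q$, is a map
\[
K(\ZZ^2,m)\longrightarrow K(\CC^\times,2m)~.
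\]
Let $X$ be its fiber.
Looping $m$ times gives an $\cE_m$-map from $\ZZ^2$ to $\sB\Pic(\cW)$, and so to the invertible objects of the category of $\cW$-modules with finite coproducts.
Let $\cR$ be the colimit of this map, which is an $m$-monoidal category by~\cite{acb}.
Its underlying category consists of the finitely supported $\ZZ^2$-graded objects of $\cW$.
Each object is a finite direct sum of invertible objects, so $\cR$ is rigid.

By construction, there is an $\cE_m$-map $\Omega^mX\to\Pic(\cR)$ that is an isomorphism on $\pi_{m-1}\cong\CC^\times$.
Let $L$ and $L'$ be the invertible objects of degrees $(1,0)$ and $(0,1)$.
Up to inversion, the class of $\sigma_{L,L'}$ is the Whitehead product of the two generators of $\pi_mX$, which is $q^{\pm1}$.
Put
\[
V=\uno\oplus L~,\qquad W=L'\oplus(L\ot L')~,\qquad M=L\ot L'~.
\]
The summand of $V\ot W$ of degree $(1,1)$ is
\[
\bigl(\uno\ot(L\ot L')\bigr)\oplus(L\ot L')~\simeq~M\oplus M~.
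\]
The family $\sigma$ is natural in both objects, and it is trivial when one of them is the unit.
So $\sigma_{V,W}$ acts on this summand by the matrix $\delta=\mathsf{diag}(1,q^{\pm1})$.
As $\delta$ is not central in $\GL_2(\CC)$, its commutators with elements of $\GL_2(\CC)$ normally generate the perfect group $\SL_2(\CC)$.

\medskip
\noindent{\bf Case $n=3$.}
Here $\sigma_{V,W}$ is an element of
\[
\pi_1\bigl(\Obj(\cR),V\ot W\bigr)~\cong~\CC^\times\times\GL_2(\CC)\times\CC^\times
\]
with middle coordinate $\delta$.
By Observation~\ref{o.null}, it vanishes in each $\pi_1\Obj(\cQ_i)$, and hence so does $\SL_2(\CC)$.
By Observation~\ref{o.perfect}, the group $\SL_2(\CC)$ vanishes in $\pi_1\Obj(\limit_i\cQ_i)$.
This contradicts full faithfulness.

\medskip
\noindent{\bf Case $n=4$.}
Here $\sigma_{V,W}$ is a loop of automorphisms of $V\ot W$, based at the identity.
Let $f\colon M\to V\ot W\to M$ be the diagonal into the summand $M\oplus M$ followed by the codiagonal.
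Composing the loop with these two morphisms gives the element
\[
\delta~\in~\GL_2(\CC)~\cong~\pi_1\bigl(\Map_\cR(M,M),f\bigr)~.
\]
By Observation~\ref{o.null}, it vanishes in the corresponding morphism space of each $\cQ_i$, and hence so does $\SL_2(\CC)$.
Morphism spaces in a limit are limits of morphism spaces.
So Observation~\ref{o.perfect} again contradicts full faithfulness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.intro}]
Statements~(1) and~(2) are Theorem~\ref{t.main}, and statement~(3) is Theorem~\ref{t.embed}.
For $n\leq4$, statement~(1) fails by Theorem~\ref{t.sharp}.
Statement~(2) implies statement~(1): evaluate the last display in the proof of Theorem~\ref{t.main} on the rigid $(n-1)$-monoidal categories $\cR'$ freely generated by the categories $[q]\in\bDelta$.
So~(2) fails for $n\leq4$ as well.
\end{proof}

\begin{thebibliography}{CPTVV}

\bibitem[ACB]{acb} Antol\'in-Camarena, Omar; Barthel, Tobias. A simple universal property of Thom ring spectra. J. Topol. 12 (2019), no. 1, 56--78.

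\bibitem[AF1]{sym} Ayala, David; Francis, John. Symmetries of a rigid braided category. Preprint, 2022.

\bibitem[AF2]{tangle} Ayala, David; Francis, John. The tangle hypothesis: dimension 1. Preprint, 2024. arXiv:2410.23965.

\bibitem[BS]{bs} Barkan, Shaul; Steinebrunner, Jan. Segalification and the Boardman--Vogt tensor product. Preprint, 2023.

\bibitem[CPTVV]{cptvv} Calaque, Damien; Pantev, Tony; To\"en, Bertrand; Vaqui\'e, Michel; Vezzosi, Gabriele. Shifted Poisson structures and deformation quantization. J. Topol. 10 (2017), no. 2, 483--584.

\bibitem[Co]{cohen} Cohen, Frederick. The homology of $\cC_{n+1}$-spaces, $n\geq0$. In: The homology of iterated loop spaces. Lecture Notes in Mathematics, Vol. 533. Springer-Verlag, 1976.

\bibitem[De]{deligne} Deligne, Pierre. Cat\'egories tannakiennes. The Grothendieck Festschrift, Vol. II, 111--195. Birkh\"auser, 1990.

\bibitem[Du]{dundas} Dundas, Bj{\o}rn Ian. Relative K-theory and topological cyclic homology. Acta Math. 179 (1997), no. 2, 223--242.

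\bibitem[Go]{calc2} Goodwillie, Thomas. Calculus II: analytic functors. K-Theory 5 (1991/92), no. 4, 295--332.

\bibitem[GK]{gk} Goodwillie, Thomas; Klein, John. Multiple disjunction for spaces of smooth embeddings. J. Topol. 8 (2015), no. 3, 651--674.

\bibitem[Ha]{haugseng} Haugseng, Rune. On lax transformations, adjunctions, and monads in $(\infty,2)$-categories. High. Struct. 5 (2021), no. 1, 244--281.

\bibitem[HH]{hh} Hausmann, Jean-Claude; Husemoller, Dale. Acyclic maps. Enseign. Math. (2) 25 (1979), 53--75.

\bibitem[Ho]{hopkins} Hopkins, Michael. Formulations of cocategory and the iterated suspension. Ast\'erisque 113--114 (1984), 212--226.

\bibitem[Ki]{kirby} Kirby, Robion. Stable homeomorphisms and the annulus conjecture. Ann. of Math. (2) 89 (1969), 575--582.

\bibitem[Lu1]{HTT} Lurie, Jacob. Higher topos theory. Annals of Mathematics Studies, 170. Princeton University Press, 2009.

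\bibitem[Lu2]{HA} Lurie, Jacob. Higher algebra. Preprint, 2017.

\bibitem[RS]{rs} Ragimov, Shaul; Schlank, Tomer. The $\infty$-categorical reflection theorem and applications. Preprint, 2022.

\bibitem[Re]{rezk} Rezk, Charles. A model for the homotopy theory of homotopy theory. Trans. Amer. Math. Soc. 353 (2001), no. 3, 973--1007.

\bibitem[We]{weiss} Weiss, Michael. Embeddings from the point of view of immersion theory: Part I. Geom. Topol. 3 (1999), 67--101.

\end{thebibliography}

\end{document}
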